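\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{mthm}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\d{\mathsf{d}}
\def\s{\mathsf{s}}
\def\k{\mathsf{k}}
\def\g{\mathsf{g}}
\def\div{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\bmu}{\bar\mu}
\newcommand{\ep}{\varepsilon}
\newcommand{\err}{\mathfrak{e}}
\newcommand{\p}{\partial}
\newcommand{\indic}{\mathbf{1}}

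\title[Propagation of chaos for all diffusive log/Riesz flows]{Uniform-in-time propagation of chaos for all diffusive log/Riesz flows without confinement via a local law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove entropic propagation of chaos, uniformly in time and at a polynomial rate, for Brownian particles in $\R^\d$, $\d\ge2$, with Hamiltonian, gradient, or mixed log/Riesz interaction of any order $0\le\s<\d$. There is no confinement, and the only hypotheses are on the initial data. Rosenzweig and Serfaty obtained such estimates conditionally on Hessian bounds for the mean-field log density, and for Hamiltonian flows only if $\s=0$ or $\s<\d-2$. The main step is a local law for the empirical measure down to the scale $N^{-1/\d+\ep}$, which holds for any odd, nonattractive force of the same size. Its proof controls close encounters pathwise, by means of a convex function taken from sum-of-norms clustering. For Hamiltonian flows with $0<\s<2$, which is the whole Riesz range in the plane, and near-Gaussian mean-field data, we also obtain the rate $1/N$ and generation of chaos from any initial law of finite relative entropy.
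\end{abstract}

\maketitle

\section{Introduction}
We study $N$ particles in $\R^\d$, $\d\ge2$, evolving according to
\begin{equation}\label{eq:SDE}
dx_i=\frac1N\sum_{j\ne i}\k(x_i-x_j)\,dt+\sqrt{\frac2\beta}\,dW_i,\qquad x_i|_{t=0}=x_i^\circ,
\end{equation}
with $\beta\in(0,\infty)$ and independent Brownian motions $W_i$. Our main interest is in the \emph{log/Riesz} forces
\begin{equation}\label{eq:riesz}
\k=\M\nabla\g,\qquad \g(x)=\begin{cases}-\log|x|,&\s=0,\\ \frac1\s|x|^{-\s},&0<\s<\d,\end{cases}\qquad \M=-a\I+\A,
\end{equation}
where $a\ge0$ and $\A$ is antisymmetric. The flow is \emph{Hamiltonian} if $a=0$ and \emph{gradient} if $\A=0$. In the plane, the Hamiltonian flows are the stochastic point vortex systems of the generalized surface quasi-geostrophic (SQG) family, with $\s=0$ corresponding to Navier--Stokes and $\s=1$ to viscous SQG.

As $N\to\infty$, the empirical measure $\mu_N^t\coloneqq\frac1N\sum_i\delta_{x_i(t)}$ should approach the solution of the \emph{mean-field equation}
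\begin{equation}\label{eq:MF}
\p_t\mu+\div(\mu\,\k*\mu)=\frac1\beta\Delta\mu,\qquad \mu|_{t=0}=\mu^\circ,
\end{equation}
and the joint law $f_N^t$ of the particles should be close to $(\mu^t)^{\otimes N}$. The latter property is \emph{propagation of chaos}.

For singular forces, quantitative results come mostly from the relative entropy method of Jabin and Wang \cite{JW18}, the modulated energy method \cite{Ser20,RS23,HCRS25}, and the modulated free energy of Bresch, Jabin, and Wang \cite{BJW19}. On the torus, the last of these gives uniform-in-time bounds for gradient Riesz flows \cite{CdCRS25}. In the whole space, the planar logarithmic cases were treated in \cite{FW23,CFGW24}.

The work closest to ours is that of Rosenzweig and Serfaty \cite{RS24}. By passing to self-similar coordinates, they bound the relative entropy or the modulated free energy in $\R^\d$ without confinement. Their Theorem~1 has two limitations. First, it is conditional on an $L^\infty$ bound for the Hessian of the logarithm of the ratio of the mean-field density to an equilibrium, and this bound must be integrable in time for the estimate to be uniform. Its verification is left to a companion paper; for $\s=0$, see \cite{MRW24}. Second, Hamiltonian flows are covered only if $\s=0$ or $\s<\d-2$. In the plane, this excludes every $\s>0$.

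Later progress on gradient flows includes errors of the sharp order $1/N$ for $\s<\d/2$ \cite{DGR26,WZ26} and a uniform logarithmic Sobolev inequality (LSI) for the planar Coulomb gas \cite{Ros26}. Hierarchy, duality, and semigroup methods \cite{BJS25,BDJ24,CRT26} do not need a gradient structure, but they require at least $\k\in L^1_{loc}$, that is, $\s<\d-1$. To our knowledge, Hamiltonian flows at positive temperature have not been treated in the full range $\s<\d$. The present paper removes both limitations, for independent initial positions.

\subsection{Relative entropy and the It\^o correction}
We measure chaos by the normalized relative entropy, whose dissipation is the normalized relative Fisher information:
\[
H_N(f_N|g_N)\coloneqq\frac1N\int\log\frac{f_N}{g_N}\,df_N,\qquad I_N(f_N|g_N)\coloneqq\frac1N\int\Big|\nabla\log\frac{f_N}{g_N}\Big|^2df_N .
\]
We write $H=H_1$. If $f_N$ is exchangeable, its marginals satisfy $H(f_{N;k}|\mu^{\otimes k})\le kH_N(f_N|\mu^{\otimes N})$.

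The time derivative of $H_N(f_N^t|(\mu^t)^{\otimes N})$ contains a pair term of size $|x-y|^{-\s}$, which is usually controlled by the modulated energy. The noise contributes a term with kernel $\Delta\g$ to the derivative of that energy. If $\s<\d-2$, this term is nonpositive up to a small error, and for gradient flows it is absorbed by the dissipation of the free energy. For Hamiltonian flows with $\s\ge\d-2$, neither mechanism is available \cite[Section 1.1]{RS24}. We therefore do not use a Gr\"onwall argument for the energy.

\subsection{The short-range forces}
Let $G_\tau$ be the kernel of $e^{\tau\Delta}$. We follow the density $G_{\ell^2}*\mu_N^t$ at a scale $\ell$ slightly above $N^{-1/\d}$. Mollified empirical measures are a standard tool for moderately interacting particles \cite{Oel85,ORT23,CRT26}, and Nguyen and Serfaty \cite{NS26} use heat kernel mollification for singular systems without noise.

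While this density is bounded, a ball of radius $\ell$ contains few particles. Since $\s<\d$, forces of range greater than some $\lambda\ll\ell$ are then dominated by diffusion at the scale $\ell$. Forces of shorter range can be arbitrarily large, and we never estimate their size. Instead we construct a convex function of the positions, which yields two facts. Odd forces of range $\lambda$ acting among $m$ particles cannot displace any of them by more than $2m\lambda$. If the forces are also nonattractive, close encounters occupy a small fraction of the time. As such forces preserve the center of mass of each cluster, their net effect on the mollified density is negligible.

The resulting local law is upgraded to an entropy bound by comparing the dissipations of the microscopic and macroscopic free energies. This is a quantitative form of an argument of Fournier, Hauray, and Mischler \cite{FHM14}, in the spirit of \cite{SS04}. The self-similar coordinates of \cite{RS24} then handle large times.

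\subsection{Main results}

\begin{mthm}\label{thm:main}
Let $\d\ge2$, $0\le\s<\d$, and let $\k$ be given by \eqref{eq:riesz}. Let $\mu^\circ$ be a bounded probability density with a finite fourth moment, such that $\|\mu^\circ(\cdot+h)-\mu^\circ\|_{L^1}\le C|h|^c$ for some $C,c>0$ and all $h$. Suppose that $f_N^0=(\mu^\circ)^{\otimes N}$. Then there are $\alpha>0$ and $N_0$ such that, for $N\ge N_0$,
\begin{equation}\label{eq:main}
\sup_{t\ge N^{-\alpha}}H_N\big(f_N^t\,|\,(\mu^t)^{\otimes N}\big)\le N^{-\alpha}.
\end{equation}
If moreover $\mu^\circ\in W^{1,1}\cap W^{1,\infty}$ and $\mu^\circ\ge ce^{-C|x|^2}$, the supremum may be taken over all $t\ge0$.
\end{mthm}

For example, $\mu^\circ$ may be the uniform density on a ball. The local law behind Theorem~\ref{thm:main} does not use the form \eqref{eq:riesz}. It only needs $\k\in C^1(\R^\d\setminus\{0\})$ and
\begin{equation}\label{eq:K}
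\k(-x)=-\k(x),\qquad |\k(x)|+|x||\nabla\k(x)|\le C|x|^{-\s-1},\qquad x\cdot\k(x)\ge0 .
\end{equation}
This includes $\k=\M\nabla\g$ for every matrix with $\M\xi\cdot\xi\le0$. We fix
\[
\theta\coloneqq\tfrac12\min(1,\d-\s),\qquad \ep_0\coloneqq\frac{\theta}{200(\d+2)^3}.
\]

\begin{mthm}\label{thm:local}
Let $\d\ge2$, $0\le\s<\d$, and assume \eqref{eq:K}. Let $T\in(0,\infty]$, and let $\mu$ be a mild solution of \eqref{eq:MF} on $[0,T]$, with values in probability densities, such that $\|\mu^t\|_{L^\infty}\le C_0(1+t)^{-\d/2}$. Given $\ep\in(0,\ep_0]$, set $\ell\coloneqq N^{(\ep-1)/\d}$. There are $\alpha>0$ and $N_0$ with the following property. If $N\ge N_0$ and the distinct points $x_i^\circ$ satisfy
\begin{equation}\label{eq:init}
\|G_{\ell^2}*(\mu_N^0-\mu^\circ)\|_{L^\infty}\le N^{-\ep/4},
\end{equation}
then, with probability at least $1-e^{-N^\alpha}$,
\begin{equation}\label{eq:local}
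\sup_{0\le t\le\min(T,N^\alpha)}\|G_{\ell^2}*(\mu_N^t-\mu^t)\|_{L^\infty}\le N^{-\alpha}.
\end{equation}
\end{mthm}

If $T<\infty$, the hypothesis on $\mu$ only says that it is bounded. For the forces \eqref{eq:riesz}, it holds with $T=\infty$ for all bounded data (Lemma~\ref{lem:MF}).

Our last result recovers the order $1/N$, which is the rate known for smooth forces and for the vortex model, and it allows correlated initial positions.

\begin{mthm}\label{thm:sharp}
Let $\d\ge2$, $0<\s<2$, and let $\k$ be given by \eqref{eq:riesz} with $a=0$. Let $\mu^\circ$ be a probability density such that, for some $c>0$, the function $\log\mu^\circ+c|x|^2$ is bounded together with all its derivatives. Then there are $C,\kappa>0$ such that, for every $N$, every initial law $f_N^0$ of finite relative entropy, and all $t\ge0$,
\begin{equation}\label{eq:sharp}
H_N\big(f_N^t\,|\,(\mu^t)^{\otimes N}\big)\le\frac{C}{(1+t)^{\kappa}}\Big(H_N\big(f_N^0\,|\,(\mu^\circ)^{\otimes N}\big)+\frac1N\Big).
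\end{equation}
\end{mthm}

In \cite{RS24}, the order $1/N$ for the entropy alone is obtained only for $\s=0$.

\begin{remark}
The exponent $\alpha$ in Theorem~\ref{thm:main} is small and far from optimal, and we reach the order $1/N$ only in the setting of Theorem~\ref{thm:sharp}. Outside that setting we assume independent initial positions, whereas the conditional estimates of \cite{RS24} apply, in their range, to general initial laws. We do not prove generation of chaos for gradient flows, and we do not consider $\d=1$.
\end{remark}

\subsection{Organization of paper}
Section~\ref{sec:reg} collects basic estimates for \eqref{eq:SDE} and \eqref{eq:MF}. Theorem~\ref{thm:local} is proved in Section~\ref{sec:local}, and Theorem~\ref{thm:main} in Section~\ref{sec:main}. Section~\ref{sec:sharp}, which relies only on Section~\ref{sec:reg}, contains the proof of Theorem~\ref{thm:sharp}.

\section{Regularity estimates}\label{sec:reg}
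Rescaling time multiplies $\k$ by a positive constant, so we take $\beta=1$ from now on. Constants $C,c>0$ may depend on the data, but not on $N$, on time, or on the cutoff parameters. We write $x_{ij}=x_i-x_j$ and $\|\cdot\|_q=\|\cdot\|_{L^q}$.

Fix a smooth, radially nonincreasing function $\chi$, equal to $1$ on $B_{1/2}$ and supported in $B_1$. Set $\k_r\coloneqq(1-\chi(\cdot/r))\k$ and $\k_0\coloneqq\k$. In the case \eqref{eq:riesz}, we have $\k_r=\M\nabla\g_r$, where $\g_r$ is smooth, radially nonincreasing, and equal to $\g$ outside $B_r$. Moreover, $\g_r\uparrow\g$ as $r\downarrow0$.

\subsection{The particle system}
The following lemma is proved by induction on clusters, a device also used in \cite{FJ17}.

\begin{lemma}\label{lem:coll}
Assume \eqref{eq:K}. From distinct initial points, \eqref{eq:SDE} has a unique global strong solution, and there are almost surely no collisions.
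\end{lemma}

\begin{proof}
The solution exists up to the first time $\zeta$ at which $\min_{i\neq j}|x_{ij}|$ tends to zero along a sequence of times. For a set $S$ of $m\ge2$ indices with barycenter $\bar x_S$, let $R_S\coloneqq\sum_{i\in S}|x_i-\bar x_S|^2$. We show by downward induction on $m$ that $\inf_{t<\zeta\wedge T}R_S>0$ almost surely, for each $T<\infty$. The case $m=2$ gives $\zeta=\infty$.

Stop the process when some $R_{S\cup\{j\}}$, $j\notin S$, is at most $\delta$. Before this time, $R_S\le\delta/16$ implies that all other particles are at distance at least $\sqrt\delta/2$ from $S$. The internal forces contribute $\frac1N\sum_{i\ne j\in S}x_{ij}\cdot\k(x_{ij})\ge0$ to the drift of $R_S$. So in this region the drift is at least $2\d(m-1)-C_\delta\sqrt{R_S}\ge4-C_\delta\sqrt{R_S}$, while $d\langle R_S\rangle=8R_S\,dt$.

Choose a nondecreasing $C^2$ function $\Psi$, equal to $\log R+C_\delta\sqrt R$ near $0$ and constant for $R\ge\delta/16$. By It\^o's formula, the drift of $\Psi(R_S)$ is bounded below. As $\Psi$ is bounded above, $\Psi(R_S)$ cannot approach $-\infty$ in finite time. Letting $\delta\to0$ and using the induction hypothesis, which is vacuous for $m=N$, completes the proof.
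\end{proof}

In particular, on any bounded time interval, the system driven by $\k_\sigma$ almost surely coincides with \eqref{eq:SDE} once $\sigma$ is small enough. We use this, together with the lower semicontinuity of relative entropy, to do all entropy computations with smooth forces.

\subsection{The mean-field equation}
We will use the elementary Gaussian bound
\begin{equation}\label{eq:gauss}
|\nabla^jG_{\tau'}(y')|\le C_j\tau^{-j/2}G_{4\tau}(y)\qquad\text{if }\tfrac\tau2\le\tau'\le\tau\text{ and }|y-y'|\le2\sqrt\tau,
\end{equation}
and its consequence
\begin{equation}\label{eq:gauss2}
|\nabla G_\tau(y)-\nabla G_\tau(z)|\le C\tau^{\vartheta/2-1}|y-z|^{1-\vartheta}\big(G_{4\tau}(y)+G_{4\tau}(z)\big),\qquad \vartheta\in[0,1].
\end{equation}
With $\psi=G_\tau(x-\cdot)$, define the symmetric bilinear form
\[
\Bc_\tau(f,h)(x)\coloneqq\frac12\iint(\nabla\psi(y)-\nabla\psi(z))\cdot\k(y-z)f(y)h(z)\,dy\,dz .
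\]
Since $\k$ is odd, $\Bc_\tau(f,f)=-e^{\tau\Delta}\div(f\,\k*f)$ for smooth $f$. A \emph{mild solution} is a solution of $\mu^t=e^{t\Delta}\mu^\circ+\int_0^t\Bc_{t-v}(\mu^v,\mu^v)\,dv$ that is locally bounded in time with values in $L^1\cap L^\infty$. We write $\Bc^r$ for the form with kernel $\k_r$.

Fix $p\in(1,\frac{\d}{\d-\s-\theta})$, and introduce the scale-invariant norms
\[
\|f\|_{(t)}\coloneqq(1+t)^{\frac\d2(1-\frac1p)}\|f\|_p+(1+t)^{\frac\d2}\|f\|_\infty .
\]
Splitting the kernel at radius $\sqrt{1+t}$ gives $\||\cdot|^{-\s-\theta}*|f|\|_\infty\le C(1+t)^{-\theta/2}\|f\|_{(t)}$. Hence \eqref{eq:gauss2} with $\vartheta=\theta$ yields, uniformly in $r\ge0$, $t\ge0$, and $q\in[1,\infty]$,
\begin{align}
\|\Bc^r_\tau(f,h)\|_q&\le C\tau^{\theta/2-1}(1+t)^{-\theta/2}\big(\|f\|_q\|h\|_{(t)}+\|h\|_q\|f\|_{(t)}\big),\label{eq:bil}\\
\|(\Bc_\tau-\Bc^r_\tau)(f,f)\|_\infty&\le C\tau^{\theta/2-1}r^{\theta}\|f\|_\infty^2\qquad(r\le1).\label{eq:bil2}
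\end{align}
By \eqref{eq:bil} and the contraction principle, \eqref{eq:MF} is locally well posed in $L^1\cap L^\infty$. For a solution bounded in this space,
\begin{equation}\label{eq:shorttime}
\|\mu^{t+h}-e^{h\Delta}\mu^t\|_{L^1\cap L^\infty}\le Ch^{\theta/2},\qquad 0\le h\le1 .
\end{equation}
In the case \eqref{eq:riesz}, splitting $\k=(\k-\k_1)+\k_1$ and using oddness also gives
\begin{equation}\label{eq:conv}
\|\nabla^j\k*f\|_\infty+\|\nabla^{j+1}\g*f\|_\infty\le C_j\big(\|\nabla^{j+1}f\|_\infty+\|f\|_1\big).
\end{equation}

\begin{lemma}\label{lem:MF}
Assume \eqref{eq:riesz}, and let $\mu^\circ$ be a bounded probability density. Then the mild solution is global, takes values in probability densities, and satisfies
\begin{equation}\label{eq:smooth}
\|\nabla^j\mu^t\|_1+(1+t)^{\d/2}\|\nabla^j\mu^t\|_\infty\le C_jt^{-j/2},\qquad j\ge0 .
\end{equation}
If $\mu^\circ$ has a finite fourth moment, then
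\begin{equation}\label{eq:mom}
\int|x|^q\,d\mu^t\le C(1+t)^{q/2}\quad(q=2,4),\qquad \mu^t(x)\ge ct^{-\d/2}e^{-C(1+|x|^2)/t}.
\end{equation}
If $\mu^\circ\in W^{j,1}\cap W^{j,\infty}$, then $\mu^t$ is bounded in this space for $t\le1$.
\end{lemma}

\begin{proof}
The form $\Bc_\tau$ obeys the Leibniz rule, and $\Bc_\tau=e^{\tau\Delta/2}\Bc_{\tau/2}$. In the Duhamel integral, put derivatives on the heat kernel for $v<t/2$ and on $\mu^v$ for $v>t/2$. The contraction argument then also closes in the norm $\sum_{i\le j}\sup_tt^{i/2}\|\nabla^i\mu^t\|_{L^1\cap L^\infty}$, for a time depending only on $j$ and $\|\mu^\circ\|_{L^1\cap L^\infty}$. The Leibniz rule alone gives propagation of regularity. Splitting $\k$ at radius $\sqrt t$, we get $\|\k*\mu^t\|_\infty\le Ct^{(\theta-1)/2}$ for small $t$. Thus $\mu$ solves a linear Fokker--Planck equation with drift in $L^2_tL^\infty_x$, and it remains a probability density.

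For $q\ge2$,
\[
\frac{d}{dt}\int\mu^q=-\frac{4(q-1)}{q}\int|\nabla\mu^{q/2}|^2+a(q-1)\int\mu^q\,\Delta\g*\mu .
\]
The last integral is nonpositive. Indeed, $-\Delta\g$ is a positive measure if $\s\le\d-2$. Otherwise, convolution with it is a positive multiple of $(-\Delta)^{(\s+2-\d)/2}$, and the Stroock--Varopoulos inequality applies. So all $L^q$ norms decrease, the solution is global, and the Nash--Moser argument gives $\|\mu^t\|_\infty\le Ct^{-\d/2}$ (cf.\ \cite{CL95,RS23}). For $R\ge1$, the function $R^\d\mu^{R^2t}(Rx)$ solves \eqref{eq:MF} with the smaller force $R^{-\s}\k$. This extends the short-time smoothing to \eqref{eq:smooth}, and it gives $\|\k*\mu^t\|_\infty\le Ct^{-1/2}$ for all $t>0$.

The moment bounds follow from the symmetrized weak formulation, because $|\cdot|^{-\s}*\mu^t$ is bounded. For the lower bound, we use Aronson's theorem \cite{Aro68}: the fundamental solution of a Fokker--Planck equation with bounded drift has a Gaussian lower bound on unit time intervals, with constants depending only on $\d$ and the size of the drift. We apply it on $[t/2,t]$ after rescaling, noting that $\mu^{t/2}$ has mass at least $\frac12$ in a ball $B_{C\sqrt{1+t}}$.
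\end{proof}

\subsection{The self-similar coordinates}\label{ssec:ss}
Assume \eqref{eq:riesz}. As in \cite{RS24}, set $\xi=x/\sqrt{1+t}$ and $\tau=\log(1+t)$, and let $\bmu^\tau,\bar f_N^\tau$ be the images of $\mu^t,f_N^t$. Relative entropies are unchanged, and
\begin{equation}\label{eq:MFss}
\p_\tau\bmu=\Delta\bmu+\tfrac12\div(\xi\bmu)-e^{-\s\tau/2}\div(\bmu\,\k*\bmu).
\end{equation}
Let $a_\infty\coloneqq a\indic_{\s=0}$, and define
\[
\Ec(\varrho)\coloneqq\frac12\iint\g(x-y)\,d\varrho\,d\varrho,\qquad \Gc(\varrho)\coloneqq\int\Big(\log\varrho+\frac{|\xi|^2}4\Big)d\varrho+a_\infty\Ec(\varrho).
\]
The energy $\Ec$ is convex on probability densities. The unique minimizer $\mu_\infty$ of $\Gc$ is the thermal equilibrium measure \cite[Chapter 2]{SerLN}, and $\log\mu_\infty+|\xi|^2/4+a_\infty\g*\mu_\infty$ is constant. Consequently,
\begin{equation}\label{eq:eq}
\mu_\infty\le Ce^{-|\xi|^2/8},\qquad H(\varrho|\mu_\infty)\le\Gc(\varrho)-\Gc(\mu_\infty).
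\end{equation}
If $a_\infty=0$, then $\mu_\infty$ is the Gaussian $\gamma\coloneqq(4\pi)^{-\d/2}e^{-|\xi|^2/4}$.

\begin{lemma}\label{lem:relax}
If $\mu^\circ$ is bounded with a finite fourth moment, then $\Gc(\bmu^\tau)-\Gc(\mu_\infty)\le Ce^{-c\tau}$ for $\tau\ge1$.
\end{lemma}

\begin{proof}
We use a convexity argument from \cite{Chi22,NWS22}. Let $w=\nabla\g*\bmu^\tau$, which is uniformly bounded for $\tau\ge1$ by \eqref{eq:conv} and \eqref{eq:smooth}. Let $\pi$ be the probability density proportional to $\exp(-|\xi|^2/4-a_\infty\g*\bmu^\tau)$, and let $\Xi=\nabla\log(\bmu^\tau/\pi)$. The Hamiltonian part of \eqref{eq:MFss} does not change $\Gc$, because $\div\A w=0$, $w\cdot\A w=0$, and $\int\xi\cdot\A w\,d\bmu^\tau=0$. Therefore
\[
\frac{d}{d\tau}\Gc(\bmu^\tau)=-\int\Xi\cdot\big(\Xi+(ae^{-\s\tau/2}-a_\infty)w\big)\,d\bmu^\tau\le-\frac12\int|\Xi|^2d\bmu^\tau+Ce^{-\s\tau}\indic_{\s>0}.
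\]
If $V$ is Lipschitz, the probability measure proportional to $e^{-V}\gamma$ satisfies an LSI whose constant is controlled by $\|\nabla V\|_\infty$ \cite{AS94}. Thus $\int|\Xi|^2d\bmu^\tau\ge cH(\bmu^\tau|\pi)$. Finally, convexity of $\Ec$ gives $\Gc(\mu_\infty)\ge\Gc(\bmu^\tau)+H(\mu_\infty|\pi)-H(\bmu^\tau|\pi)$, so that $H(\bmu^\tau|\pi)\ge\Gc(\bmu^\tau)-\Gc(\mu_\infty)$. We conclude by Gr\"onwall's lemma.
\end{proof}

\section{The local law}\label{sec:local}
In this section we assume the hypotheses of Theorem~\ref{thm:local}, and $N$ is large. If $T<\infty$, we extend $\mu$ slightly past $T$ and enlarge $C_0$. Besides $\ell$, which satisfies $N\ell^\d=N^\ep$, we use the parameters
\[
n\coloneqq\lceil N^{2\ep}\rceil,\qquad \Lambda\coloneqq\ell n^{-4},\qquad \lambda\coloneqq\Lambda n^{-12},\qquad \eta\coloneqq\ell^{1/(2\d+4)} .
\]
Thus $\lambda\ll\Lambda\ll\ell\ll\eta\ll1$. Since $\ep\le\ep_0$,
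\begin{equation}\label{eq:small}
\ell^{\d-\s}\le\ell^\theta\le\eta^\theta\le n^{-20(\d+1)} .
\end{equation}
We prove the following more precise form of Theorem~\ref{thm:local}. We set $T_N\coloneqq\min(T,N^\alpha)$, where $\alpha\le\ep$ will be chosen at the end.

\begin{prop}\label{prop:local}
Let the particles be driven by $\k_\sigma$ with $0\le\sigma\le\lambda/2$, while $\mu$ solves \eqref{eq:MF} with the force $\k$. Assume \eqref{eq:init}. With probability at least $1-e^{-N^\alpha}$, the bound \eqref{eq:local} holds and, for all $t\le T_N$ and $r\in(0,1]$,
\begin{equation}\label{eq:virial}
\int_0^t\frac1{N^2}\sum_{0<|x_{ij}|\le r}x_{ij}\cdot\k_\sigma(x_{ij})\,dv\le C(1+t)\big(r^{\d-\s}+n^{-1}\big).
\end{equation}
The constants $\alpha,N_0,C$ do not depend on $\sigma$.
\end{prop}

We set $\rho^t\coloneqq G_{\ell^2}*\mu_N^t$ and split the drift of the $i$th particle as $b_i+F_i$, where
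\[
b_i\coloneqq\k_\lambda*\mu_N(x_i),\qquad F_i\coloneqq\frac1N\sum_{j\ne i}\k^\flat(x_{ij}),\qquad \k^\flat\coloneqq\k_\sigma-\k_\lambda .
\]
About $\k^\flat$, we only use that it is odd, that it is supported in $B_\lambda$, and that $x\cdot\k^\flat(x)\ge0$.

\subsection{A convex function adapted to collisions}
The function below is a mollification of the optimal value in sum-of-norms clustering. The fact that this clustering method merges nearby points is known in that literature (see \cite{HJBV11} for the method); we include the short proof.

\begin{lemma}\label{lem:theta}
For $m\ge2$ and $L>0$, there is a smooth convex function $\Theta=\Theta_{m,L}$ on $(\R^\d)^m$ such that $|\nabla_i\Theta|\le m$ for all $i$, and
\begin{equation}\label{eq:theta}
\nabla_i\Theta(X)-\nabla_j\Theta(X)=\frac{x_i-x_j}{L}\qquad\text{whenever }|x_i-x_j|\le L .
\end{equation}
At such points, each vector $V=(e_i-e_j)\otimes w$ with $w\in\R^\d$ satisfies $\nabla^2\Theta\,V=V/L$. In particular, $\Delta\Theta\ge1/L$ there.
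\end{lemma}

\begin{proof}
Define
\[
\Theta_0(X)\coloneqq\min_{Y\in(\R^\d)^m}\Big(\frac{|X-Y|^2}{2L}+\sum_{i<j}|y_i-y_j|\Big).
\]
This is the Moreau envelope of a convex function. So it is convex and $C^1$, and $\nabla\Theta_0=(X-Y)/L$, where $Y$ is the minimizer. This vector is a subgradient of the sum at $Y$, whence $|\nabla_i\Theta_0|\le m-1$.

We claim that $|x_{ij}|\le2L$ implies $y_i=y_j$. If not, let $e=(y_i-y_j)/|y_i-y_j|$, and replace $y_i,y_j$ by $y_i-te,y_j+te$ with $t>0$ small. By convexity, none of the sums $|y_i-y_l|+|y_j-y_l|$, $l\neq i,j$, increases, while $|y_i-y_j|$ decreases by $2t$. The derivative of the quadratic term at $t=0$ is $(x_{ij}\cdot e-|y_i-y_j|)/L<2$. This contradicts minimality.

So $\Theta_0$ satisfies \eqref{eq:theta} for $|x_{ij}|\le2L$. We obtain $\Theta$ by convolving $\Theta_0$ with an even mollifier supported in $\{\max_i|z_i|\le L/2\}$. The last assertions follow by differentiating $\nabla\Theta\cdot V=X\cdot V/L$ and using convexity.
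\end{proof}

\begin{lemma}\label{lem:move}
Let $z_1,\dots,z_m$ be $C^1$ paths with $\dot z_i=\sum_jF_{ij}(t)$, where $F_{ij}=-F_{ji}$, and $F_{ij}(t)=0$ whenever $|z_i(t)-z_j(t)|>L$. Then $|z_i(t)-z_i(0)|\le2mL$ for all $i$ and $t$.
\end{lemma}

\begin{proof}
Write $Z=(z_i)$ and $Y=Z-L\nabla\Theta_{m,L}(Z)$. Since $\dot Z=\sum_{i<j}(e_i-e_j)\otimes F_{ij}$, Lemma~\ref{lem:theta} gives $\dot Y=\dot Z-L\nabla^2\Theta\,\dot Z=0$. It also gives $|y_i-z_i|\le mL$ at all times.
\end{proof}

\subsection{One block of time}
Divide the time axis into \emph{blocks} of length $\Lambda^2$, and each block into $n^{24}$ \emph{steps} of length $\lambda^2$. Let $J$ be a block or a step, of length $h^2$. Join two particles if their distance at the beginning of $J$ is at most $25n^2h$. We call the connected components of this graph the \emph{groups} of $J$.

Set $L\coloneqq50n^2\lambda$. Let $\Omega$ be the event that the following two conditions hold for all steps and blocks in $[0,n]$.
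\begin{itemize}
\item On each step or block of length $h^2$, the oscillation of every $\sqrt2W_i$ is at most $nh$.
\item For each block $J$ and each of its groups $S$ with $2\le|S|<n$,
\[
\Big|\sqrt2\int_J\sum_{i\in S}\nabla_i\Theta_{|S|,L}\big((x_j)_{j\in S}\big)\cdot dW_i\Big|\le n^3\Lambda .
\]
\end{itemize}
The groups are determined at the beginning of $J$, and the last integral has quadratic variation at most $2n^3\Lambda^2$. Hence $\mathbb P(\Omega^c)\le N^Ce^{-cn^2}$. Put $C_1\coloneqq C_0+1$.

\begin{lemma}\label{lem:block}
Suppose that $\Omega$ holds. Let $J_0\subset[0,n]$ be a block starting at a time $t_0$ with $\|\rho^{t_0}\|_\infty\le C_1$.
\begin{enumerate}[(i)]
\item For $t\in J_0$, we have $\|\rho^t-\rho^{t_0}\|_\infty\le Cn^{-2}$, $|b_i|\le1/\ell$, and $\mu_N^t(B(y,r))\le Cr^\d$ for all $y$ and all $r\ge\ell$.
\item Let $J$ be $J_0$ or one of its steps, of length $h^2$. Each group of $J$ has fewer than $n$ members and initial diameter at most $25n^3h$. During $J$, distinct groups do not interact through $\k^\flat$, and each particle stays within $12n^2h$ of its starting point. Moreover, $|\int_JF_i\,dt|\le10n^2h$.
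\item For each $i$, the integral of $F_i$ is nonzero on at most a fraction $Cn^{-6}$ of the steps of $J_0$. Moreover,
\[
\int_{J_0}\frac1{N^2}\sum_{i\ne j}x_{ij}\cdot\k^\flat(x_{ij})\,dt\le Cn^{-6}\Lambda^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
As long as every particle is within $\ell$ of its position at time $t_0$, \eqref{eq:gauss} gives $\rho^t\le CG_{4\ell^2}*\mu_N^{t_0}\le C$. Hence $\mu_N^t(B(y,r))\le Cr^\d$ for $r\ge\ell$. In particular, a ball of radius $\ell$ contains at most $CN^\ep<n$ particles. Summing over dyadic annuli and using \eqref{eq:small},
\[
\ell|b_i|\le C\ell\big(\ell^\d\lambda^{-\s-1}+\ell^{\theta-1}\big)=C\big(\ell^{\d-\s}n^{16(\s+1)}+\ell^\theta\big)\le1 .
\]

We prove (ii) first for $J=J_0$. A group with at least $n$ members would contain a connected set of $n$ particles. This set has diameter at most $25n^3h\le\ell$, which is impossible. The diameter bound follows.

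Now consider times in $J$ up to the first one at which some particle has moved by $12n^2h\le\ell$. At these times, distinct groups are at distance greater than $n^2h>\lambda$. Let $E_i(t)$ be the displacement of $x_i$ caused by $b_i$ and $\sqrt2W_i$ since the beginning of $J$. Then $|E_i|\le h^2/\ell+nh\le2nh$. The paths $z_i=x_i-E_i$ of a given group solve $\dot z_i=F_i$, so they satisfy the hypothesis of Lemma~\ref{lem:move} with range $\lambda+4nh\le5nh$. Thus each $z_i$ moves by at most $10n^2h$, and each $x_i$ by at most $11n^2h$. The threshold $12n^2h$ is therefore never reached.

This proves (ii) for $J_0$, and the bounds of the first paragraph hold on all of $J_0$. So the same argument proves (ii) for each step. By \eqref{eq:gauss}, we also get $\|\rho^t-\rho^{t_0}\|_\infty\le Cn^2\Lambda/\ell=Cn^{-2}$, which completes (i).

For (iii), fix a group $S$ of $J_0$ with $|S|\ge2$, and apply It\^o's formula to $\Theta=\Theta_{|S|,L}$. Since $\lambda\le L$, \eqref{eq:theta} gives
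\[
\sum_{i\in S}\nabla_i\Theta\cdot F_i=\frac1{NL}\sum_{i<j\in S}x_{ij}\cdot\k^\flat(x_{ij})\ge0 .
\]
Also $\Delta\Theta\ge0$, and $\Delta\Theta\ge1/L$ on the set $J_S\subset J_0$ of times at which two members of $S$ are within distance $L$. The increment of $\Theta$ over $J_0$ is at most $12n^4\Lambda$ by (ii). The drifts $b_i$ contribute at most $n^2\Lambda^2/\ell$, and the martingale at most $n^3\Lambda$. Consequently,
\begin{equation}\label{eq:occ}
|J_S|+\int_{J_0}\frac1N\sum_{i<j\in S}x_{ij}\cdot\k^\flat(x_{ij})\,dt\le14n^4\Lambda L=700n^{-6}\Lambda^2 .
\end{equation}
Suppose that $i\in S$ and $F_i\ne0$ at some time of a step. Then $|x_{ij}|\le\lambda$ at that time for another $j\in S$. By (ii), $|x_{ij}|\le49n^2\lambda$ throughout the step, so the whole step lies in $J_S$. The first assertion of (iii) now follows from \eqref{eq:occ}. The second follows by summing \eqref{eq:occ} over the at most $N$ groups.
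\end{proof}

\subsection{The mild equation for the mollified density}
Let $t_*$ be the first block endpoint $t$ such that $t\ge T_N$ or $\|\rho^t\|_\infty>C_1$. By \eqref{eq:init}, $t_*>0$. On $\Omega$, Lemma~\ref{lem:block} applies to every block in $[0,t_*]$. Define
\[
R^t\coloneqq\rho^t-e^{t\Delta}\rho^0-\int_0^t\Bc^\eta_{t-v}(\rho^v,\rho^v)\,dv .
\]

\begin{lemma}\label{lem:res}
There is an event $\Omega'\subset\Omega$ of probability at least $1-N^Ce^{-cN^{\ep/2}}$ on which $\|R^t\|_\infty\le CN^{-\ep/4}$ for all $t\le t_*$.
\end{lemma}

\begin{proof}
Fix $x\in\R^\d$ and a block endpoint $t$, and work on $\Omega\cap\{t\le t_*\}$. Put
\[
\tau(v)\coloneqq t-v+\ell^2,\qquad \psi_v\coloneqq G_{\tau(v)}(x-\cdot),
\]
so that $\p_v\psi_v+\Delta\psi_v=0$ and $\rho^t(x)-e^{t\Delta}\rho^0(x)=\int\psi_t\,d\mu_N^t-\int\psi_0\,d\mu_N^0$.

\smallskip
\emph{Step 1: the short-range forces.} For a block starting at $t_0$, let
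\[
\Gamma_i\coloneqq\tau(t_0)^{-1}G_{4\tau(t_0)}(x-x_i(t_0)).
\]
By \eqref{eq:gauss}, $|\nabla^2\psi_v|+\ell|\nabla\p_v\psi_v|\le C\Gamma_i$ on $B(x_i(t_0),2\ell)$, for $v$ in the block. Since $4\tau(t_0)\ge\ell^2$, we have $\frac1N\sum_i\Gamma_i\le C_1/\tau(t_0)$.

On a step $[u,u']$ of this block, write $x_i(u')-x_i(u)=V_i^W+V_i^b+V_i^F$, where the three terms come from $\sqrt2W_i$, $b_i$, and $F_i$. Their sizes are at most $n\lambda$, $\lambda^2/\ell$, and $10n^2\lambda$. Taylor's formula gives
\begin{align*}
\psi_{u'}(x_i(u'))-\psi_u(x_i(u))={}&\big[\psi_{u'}(x_i(u)+V_i^W)-\psi_u(x_i(u))\big]+\int_u^{u'}\nabla\psi_v(x_i(v))\cdot b_i(v)\,dv\\
&+\nabla\psi_{u'}(x_i(u))\cdot V_i^F+O\big(\Gamma_i\,n^2\lambda\,(\lambda^2/\ell+|V_i^F|)\big).
\end{align*}
For each group $S$ of the step, $\sum_{i\in S}V_i^F=0$. We may therefore subtract from $\nabla\psi_{u'}(x_i(u))$ its value at one fixed member of $S$, and we obtain
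\[
\Big|\sum_{i\in S}\nabla\psi_{u'}(x_i(u))\cdot V_i^F\Big|\le Cn^3\lambda\sum_{i\in S}\Gamma_i|V_i^F| .
\]
By Lemma~\ref{lem:block}(iii), the total error attributed to the $i$th particle over the block is at most
\[
C\Gamma_i\Big(n^{-6}\frac{\Lambda^2}{\lambda^2}\,n^5\lambda^2+\Lambda^2\,\frac{n^2\lambda}{\ell}\Big)\le\frac{C\Gamma_i\Lambda^2}{n}.
\]
We average over $i$ and sum over blocks, using $\sum\Lambda^2/\tau(t_0)\le C\log N$. This gives
\begin{equation}\label{eq:exp}
\rho^t(x)-e^{t\Delta}\rho^0(x)=\mathcal M(t,x)+\int_0^t\!\!\int\nabla\psi_v\cdot\k_\lambda*\mu_N^v\,d\mu_N^v\,dv+O\Big(\frac{\log N}{n}\Big),
\end{equation}
where $\mathcal M(t,x)$ is $\frac1N$ times the sum of the bracketed terms over all particles and steps.

\smallskip
\emph{Step 2: the martingale.} Let $u(v)$ be the beginning of the step containing $v$. By It\^o's formula,
\[
\mathcal M(t,x)=\frac{\sqrt2}N\sum_i\int_0^t\nabla\psi_v\big(x_i(u(v))+\sqrt2(W_i(v)-W_i(u(v)))\big)\cdot dW_i(v).
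\]
On $\Omega\cap\{t\le t_*\}$, \eqref{eq:gauss} bounds the quadratic variation by $\frac CN\int_0^t\tau(v)^{-1-\d/2}dv\le CN^{-\ep}$. By the exponential martingale inequality, the event $\Omega\cap\{t\le t_*\}\cap\{|\mathcal M(t,x)|>N^{-\ep/4}\}$ has probability at most $2e^{-cN^{\ep/2}}$.

The definition of $\mathcal M$ as a finite sum shows that it is $N^C$-Lipschitz in $x$. By Lemma~\ref{lem:block}(ii), no particle travels farther than $n\ell/\Lambda^2\le N$ before $t_*$. So $|\mathcal M(t,x)|\le e^{-N}$ if $x$ is at distance at least $2N$ from all the $x_i^\circ$. A union bound over the block endpoints and over a deterministic net of $N^C$ points yields an event $\Omega'$ on which $\sup_x|\mathcal M(t,x)|\le2N^{-\ep/4}$ at all block endpoints $t\le t_*$.

\smallskip
\emph{Step 3: the long-range forces.} Write $\k_\lambda=(\k_\lambda-\k_\eta)+\k_\eta$ in \eqref{eq:exp}. For the first part, we symmetrize and use \eqref{eq:gauss2} with $\vartheta=0$. By Lemma~\ref{lem:block}(i) and \eqref{eq:small}, its contribution at time $v$ is at most
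\[
\frac C{\tau(v)}\sup_y\int_{\lambda/2\le|y-z|\le\eta}\frac{d\mu_N^v(z)}{|y-z|^\s}\le\frac{C(\ell^\d\lambda^{-\s}+\eta^{\d-\s})}{\tau(v)}\le\frac C{n\,\tau(v)} .
\]
The second part equals $-\div e^{(t-v)\Delta}[G_{\ell^2}*(\mu_N^v\,\k_\eta*\mu_N^v)](x)$. Since $\|\nabla\k_\eta\|_\infty\le C\eta^{-\s-2}$,
\[
\big|G_{\ell^2}*(\mu_N\,\k_\eta*\mu_N)-\rho\,\k_\eta*\rho\big|(z)\le C\eta^{-\s-2}\int G_{\ell^2}(z-y)(|z-y|+\ell)\,d\mu_N(y)\le C\ell\eta^{-\s-2}\le C\eta .
\]
So the second part differs from $\Bc^\eta_{t-v}(\rho^v,\rho^v)(x)$ by at most $C\eta(t-v)^{-1/2}$. After integration in $v$, both errors are $O(n^{-1}\log N)$. This proves the lemma at block endpoints.

Finally, for $t$ in a block starting at $t_0$,
\[
R^t=e^{(t-t_0)\Delta}R^{t_0}+\big(\rho^t-e^{(t-t_0)\Delta}\rho^{t_0}\big)-\int_{t_0}^t\Bc^\eta_{t-v}(\rho^v,\rho^v)\,dv .
\]
The last two terms are $O(n^{-2}+\Lambda^2\ell^{-2}+\Lambda^\theta)$, by Lemma~\ref{lem:block}(i), \eqref{eq:gauss}, and \eqref{eq:bil}.
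\end{proof}

\subsection{Stability}
We now compare $\rho^t$ with $\tilde\mu^t\coloneqq\mu^{t+\ell^2}$.

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Work on $\Omega'$ and for $t\le t_*$. The difference $w=\rho-\tilde\mu$ satisfies
\[
w^t=S^t+\int_0^t\Bc^\eta_{t-v}(w^v,\rho^v+\tilde\mu^v)\,dv,\qquad S^t\coloneqq e^{t\Delta}w^0+R^t-\int_0^t(\Bc_{t-v}-\Bc_{t-v}^\eta)(\tilde\mu^v,\tilde\mu^v)\,dv .
\]
By \eqref{eq:init}, \eqref{eq:shorttime}, \eqref{eq:bil2}, and Lemma~\ref{lem:res}, we have $\|S^t\|_\infty\le CN^{-\ep/4}$. Both $\rho$ and $\tilde\mu$ are bounded in $L^1\cap L^\infty$, so the equation for $w$ and \eqref{eq:bil} give $\|S^t\|_1\le C(1+t)$. By interpolation,
\[
\|S^t\|_{(t)}\le C(1+t)^{1+\d/2}N^{-\ep'},\qquad \ep'\coloneqq\tfrac\ep4(1-\tfrac1p).
\]

Let $y(t)\coloneqq\|w^t\|_{(t)}$, which is continuous. As long as $y\le1$, the decay hypothesis on $\mu$ gives $\|\rho^v+\tilde\mu^v\|_{(v)}\le C$, and \eqref{eq:bil} yields
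\[
y(t)\le C(1+t)^{1+\d/2}N^{-\ep'}+C\int_0^t(t-v)^{\frac\theta2-1}(1+v)^{-\frac\theta2}\Big(\frac{1+t}{1+v}\Big)^{\d/2}y(v)\,dv .
\]
Choose $K\ge1+\d/2$ so large that $C\int_0^1(1-z)^{\frac\theta2-1}z^{K-\frac{\d+\theta}2}dz\le\frac12$. The substitution $1+v=z(1+t)$ then shows that $y(t)\le2C(1+t)^KN^{-\ep'}$.

Take $\alpha=\ep'/(K+3)$. By continuity, $y\le N^{-2\alpha}$ on all of $[0,t_*]$. In particular $\|\rho^{t_*}\|_\infty\le C_1$, so $t_*\ge T_N$. Together with \eqref{eq:shorttime}, this proves \eqref{eq:local}.

For \eqref{eq:virial}, pairs with $|x_{ij}|<\lambda/2$ have $\k_\sigma=\k^\flat$ and are covered by Lemma~\ref{lem:block}(iii). By Lemma~\ref{lem:block}(i), the remaining pairs contribute at most $C(\ell^\d\lambda^{-\s}+r^{\d-\s})$ at each time.
\end{proof}

\section{Main proof}\label{sec:main}
We now prove Theorem~\ref{thm:main}. Until stated otherwise, the particles are driven by $\k_\sigma$ with $0<\sigma\le\lambda/2$, and $f_N^t$ denotes their law. We apply Proposition~\ref{prop:local} with $\ep=\ep_0$ and $T=\infty$, and call its exponent $\alpha_0$.

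Independent initial points satisfy \eqref{eq:init} with probability at least $1-e^{-N^c}$. Indeed, at a fixed $x$, Bernstein's inequality bounds the probability of a deviation $\frac12N^{-\ep/4}$ by $2e^{-cN^{\ep/2}}$. Let $R=\exp(N^{\ep/4})$. All points lie in $B_R$ with probability at least $1-CNR^{-4}$, and then both $\rho^0$ and $G_{\ell^2}*\mu^\circ$ are $o(N^{-\ep/4})$ outside $B_{2R}$. Inside $B_{2R}$, we use a net of $(RN)^C$ points. Thus the conclusions of Proposition~\ref{prop:local} hold on a \emph{good event} of probability at least $1-e^{-N^c}$.

Let $P\in[2,N^{\alpha_0}]$ be a parameter. We write $\err$ for any quantity bounded by $CP^CN^{-c}$, with $C,c$ independent of $P,N,\sigma,t$. If a quantity is at most $CP^Cr^c+r^{-C}\err$ for all $r\in[\ell,1]$, then it is at most $\err$: take for $r$ a small negative power of $N$. We refer to this as \emph{optimizing} in $r$.

\subsection{Consequences of the local law}
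Define
\begin{gather*}
U\coloneqq\frac1{2N}\sum_{i\ne j}\g_\sigma(x_{ij}),\qquad m(t)\coloneqq\int|x|^2d\mu_N^t,\\
\Cc_r(v,\varrho)\coloneqq\iint(v(x)-v(y))\cdot\nabla\g_r(x-y)\,d\varrho\,d\varrho ,
\end{gather*}
with $\g_0=\g$. By It\^o's formula,
\begin{equation}\label{eq:m}
dm=(2\d+\mathcal V)\,dt+\frac{2\sqrt2}N\sum_ix_i\cdot dW_i,\qquad \mathcal V\coloneqq\frac1{N^2}\sum_{i\ne j}x_{ij}\cdot\k_\sigma(x_{ij})=-a\,\Cc_\sigma(\mathrm{id},\mu_N)\ge0 .
\end{equation}

\begin{lemma}\label{lem:weak}
Let $0\le t'\le t\le P$ and $R\ge1$, and let $v$ be a deterministic, time-dependent vector field with $\|\nabla v\|_\infty\le1$. Denote the $1$-Wasserstein distance by $\mathbb W_1$. Then
\begin{gather}
\E\,\mathbb W_1(\mu_N^t,\mu^t)\le\err,\qquad a\Big|\int_{t'}^t\big(\E\,\Cc_\sigma(v,\mu_N)-\Cc_0(v,\mu)\big)\Big|\le\err,\label{eq:W1}\\
\Big|\E\,m(t)-\int|x|^2d\mu^t\Big|\le\err,\qquad \E\int_{|x|>R}|x|^2d\mu_N^t\le\frac{CP^2}{R^2}+R\err,\label{eq:tail}\\
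\tfrac1N\E\,U\ge\Ec(\mu^t)-\err\quad\text{at time }t.\label{eq:energy}
\end{gather}
\end{lemma}

\begin{proof}
We first show that \eqref{eq:virial} holds in expectation. Split $\k_\sigma=\k_1+(\k_\sigma-\k_1)$. As in the proof of Lemma~\ref{lem:block}, apply Lemma~\ref{lem:move}, this time to all $N$ particles. This gives
\[
\sup_{t\le P}|x_i(t)-x_i^\circ|\le CN\Big(P+\max_j\sup_{t\le P}|W_j(t)|\Big).
\]
So $\E\sup_{t\le P}m^2\le N^C$, and \eqref{eq:m} gives $\E(\int_0^P\mathcal V\,dt)^2\le N^C$. By Cauchy--Schwarz, the complement of the good event contributes at most $\err$. Since $x\cdot\k_\sigma(x)=a|x||\nabla\g_\sigma(x)|$, we obtain
\begin{equation}\label{eq:virE}
a\,\E\int_0^P\frac1{N^2}\sum_{|x_{ij}|\le r}|x_{ij}||\nabla\g_\sigma(x_{ij})|\,dt\le CPr^{\d-\s}+\err,\qquad r\in(0,1].
\end{equation}
Taking $r=1$ and using \eqref{eq:m}, we get $\E\,m(t)\le CP^C$.

Let $w=G_{\ell^2}*(\mu_N^t-\mu^t)$, which has integral zero. Then $\|w\|_1=2\int w_-\le CR^\d\|w\|_\infty+CPR^{-2}$ for every $R\ge1$. So $\E\|w\|_1\le\err$. By Cauchy--Schwarz and the second moment bounds,
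\[
\E\,\mathbb W_1(\mu_N^t,\mu^t)\le C\ell+\E\int|x||w|\le\err .
\]

For the second bound in \eqref{eq:W1}, replace $\g_\sigma$ and $\g$ by $\g_r$, with $r\ge\ell$. By \eqref{eq:virE}, this costs at most $CPr^{\d-\s}+\err$. The kernel of $\Cc_r(v,\cdot)$ is $Cr^{-\s-1}$-Lipschitz. So we may apply the first bound and optimize in $r$.

The choice $v=\mathrm{id}$ gives the first bound in \eqref{eq:tail}. The second follows from \eqref{eq:mom} and the inequality
\[
|x|^2\indic_{|x|>R}\le\tfrac43\big(|x|^2-\min(|x|^2,R^2/4)\big),
\]
since the minimum is $R$-Lipschitz.

Finally, $\frac1NU\ge\frac12\iint\g_r\,d\mu_N\,d\mu_N-\frac{\g_r(0)}{2N}$. The function $\g_r$ is $Cr^{-\s-1}$-Lipschitz, and $\iint(\g-\g_r)\,d\mu^t\,d\mu^t\le Cr^{\d-\s}$. Optimizing in $r$ gives \eqref{eq:energy}.
\end{proof}

\subsection{Relative entropy for polynomial times}
Introduce the free energies
\[
\Fc_N(f)\coloneqq\frac1N\int(\log f+aU)\,df,\qquad \Fc(\varrho)\coloneqq\int\log\varrho\,d\varrho+a\Ec(\varrho).
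\]
The drift $\k_\sigma$ is smooth and bounded, and its Hamiltonian part preserves both $U$ and Lebesgue measure. So the usual dissipation identity holds:
\[
\frac d{dt}\Fc_N(f_N^t)=-\frac1N\sum_i\int|\nabla_i\log f_N^t+a\nabla_iU|^2\,df_N^t .
\]
Let $v$ be a Lipschitz vector field. We use $|z|^2\ge2z\cdot v(x_i)-|v(x_i)|^2$ and integrate by parts, to get
\begin{equation}\label{eq:dual}
\frac d{dt}\Fc_N(f_N^t)\le-\E\,\mathcal J_\sigma(v,\mu_N^t),\qquad \mathcal J_r(v,\varrho)\coloneqq-\int(2\div v+|v|^2)\,d\varrho+a\,\Cc_r(v,\varrho).
\end{equation}

Set $\nu\coloneqq\frac1{\d+1}$. By H\"older's inequality and \eqref{eq:mom}, $\int(\mu^t)^{1-\nu}\le C(1+t)$. Hence, for $t\le P$ and $\delta\in(0,1]$,
\begin{equation}\label{eq:low}
\int\min(\mu^t,\delta)+\int\mu^t\log(1+\delta/\mu^t)\le CP\delta^\nu .
\end{equation}

\begin{lemma}\label{lem:free}
For $t\le P$, we have $\Fc_N(f_N^t)\le\Fc(\mu^t)+CP^{-c}+\err$.
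\end{lemma}

\begin{proof}
Since $f_N^0$ is a product and $\g_\sigma\le\g$, we have $\Fc_N(f_N^t)\le\Fc_N(f_N^0)\le\Fc(\mu^\circ)+C/N$.

For $t\le1$, the hypothesis on $\mu^\circ$ and \eqref{eq:shorttime} give $\|\mu^t-\mu^\circ\|_1\le Ct^c$. On sets of densities with bounded $L^\infty$ norm and bounded second moment, $\Fc$ is H\"older continuous in $L^1$. For the entropy, this follows from $|y\log y-z\log z|\le C|y-z|^{1-\nu/2}$ on bounded intervals and from Cauchy--Schwarz. For the energy, it follows from $|\g*\varrho|\le C(1+|x|)$. Thus $|\Fc(\mu^t)-\Fc(\mu^\circ)|\le Ct^c$, which proves the lemma for $t\le1/P$.

On $[1/P,P]$, put $w=\nabla\g*\mu$ and $v=\nabla\log(\mu+\delta)+aw$. By \eqref{eq:smooth} and \eqref{eq:conv}, $\|v\|_{W^{2,\infty}}\le CP^C\delta^{-C}$. So \eqref{eq:dual} and \eqref{eq:W1} give
\begin{equation}\label{eq:cmp}
\Fc_N(f_N^t)\le\Fc(\mu^{1/P})+CP^{-c}-\int_{1/P}^t\mathcal J_0(v,\mu)+\delta^{-C}\err .
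\end{equation}
Let $\phi(z)\coloneqq z\log(1+z/\delta)$, so that $\phi''(z)=\frac{z+2\delta}{(z+\delta)^2}$. Expanding the square and using \eqref{eq:MF}, respectively, we find
\begin{align*}
\mathcal J_0(v,\mu)&=\int\phi''(\mu)|\nabla\mu|^2+2a\,w\cdot\nabla\mu+a^2\mu|w|^2,\\
-\frac d{dt}\Big(\int\phi(\mu)+a\Ec(\mu)\Big)&=\int\phi''(\mu)|\nabla\mu|^2+a(1+\mu\phi''(\mu))\,w\cdot\nabla\mu+a^2\mu|w|^2 .
\end{align*}
We have $(1-\mu\phi''(\mu))\nabla\mu=\nabla\frac{\delta\mu}{\mu+\delta}$. So the two expressions differ by at most $a\|\div w\|_\infty\int\min(\mu,\delta)\le CP^C\delta^\nu$. Moreover, by \eqref{eq:low}, $\int\phi(\mu)+\log\delta$ differs from $\int\mu\log\mu$ by at most $CP\delta^\nu$. Therefore
\[
\int_{1/P}^t\mathcal J_0(v,\mu)\ge\Fc(\mu^{1/P})-\Fc(\mu^t)-CP^C\delta^\nu .
\]
We insert this in \eqref{eq:cmp} and optimize in $\delta$.
\end{proof}

\begin{prop}\label{prop:finite}
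For $t\in[1/P,P]$, we have $H_N(f_N^t|(\mu^t)^{\otimes N})\le CP^{-c}+\err$. Under the additional hypotheses in Theorem~\ref{thm:main}, this holds for all $t\in[0,P]$.
\end{prop}

\begin{proof}
Write $\mu=\mu^t$, and let $f_1=\E\mu_N^t$ be the first marginal. By Lemma~\ref{lem:free} and \eqref{eq:energy},
\[
H_N(f_N^t|\mu^{\otimes N})=\Fc_N(f_N^t)-\frac aN\E\,U-\int\log\mu\,df_1\le\int\log\mu\,d(\mu-f_1)+CP^{-c}+\err .
\]
To bound the last integral, we use only Lemma~\ref{lem:weak}, \eqref{eq:low}, and the two bounds
\begin{equation}\label{eq:two}
\|\nabla\mu\|_\infty\le CP,\qquad \log(1+1/\mu)\le CP(1+|x|^2),
\end{equation}
which hold on $[1/P,P]$ by Lemma~\ref{lem:MF}.

Write $-\log\mu=-\log(\mu+\delta)+\log(1+\delta/\mu)$. By \eqref{eq:W1},
\[
-\int\log(\mu+\delta)\,df_1\le-\int\log\mu\,d\mu+\delta^{-1}\err .
\]
Next, $\log(1+\delta/\mu)\le\sqrt\delta$ on $\{\mu\ge\sqrt\delta\}$. Hence, for $R\ge1$,
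\[
\int\log(1+\delta/\mu)\,df_1\le\sqrt\delta+CPR^2f_1(\{\mu<\sqrt\delta\})+CP\int_{|x|>R}|x|^2df_1 .
\]
Testing \eqref{eq:W1} with $\min(1,(2-\mu/\sqrt\delta)_+)$ and using \eqref{eq:low}, we get $f_1(\{\mu<\sqrt\delta\})\le CP\delta^{\nu/2}+\delta^{-1}\err$. Now take $R=\delta^{-\nu/8}$, apply \eqref{eq:tail}, and optimize in $\delta$. This gives $\int\log\mu\,d(\mu-f_1)\le\err$.

Under the additional hypotheses, $\nabla\mu^t$ and $\k*\mu^t$ are bounded for $t\le1$. Aronson's bound on $[0,t]$ then gives $\mu^t(x)\ge c\inf_{B(x,1)}\mu^\circ\ge ce^{-C|x|^2}$. So \eqref{eq:two} holds on all of $[0,P]$.
\end{proof}

Letting $\sigma\to0$, we obtain the same bound for the system \eqref{eq:SDE}.

\subsection{Large times}
For $t\ge P$, we show that both laws are close to $\mu_\infty^{\otimes N}$ in self-similar coordinates. No LSI for the $N$-particle Gibbs measure is needed, because monotonicity of the free energy is enough.

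\begin{prop}\label{prop:large}
For the system \eqref{eq:SDE} and $t\ge P$, we have $H_N(f_N^t|(\mu^t)^{\otimes N})\le CP^{-c}+\err$.
\end{prop}

\begin{proof}
For the system with cutoff $\sigma$, let $a_N\coloneqq a_\infty(1-\frac1N)$ and
\[
\Psi_\sigma(t)\coloneqq\Fc_N(f_N^t)+\frac{\E\,m(t)}{4(1+t)}+\Big(\frac\d2+\frac{a_N}4\Big)\log(1+t).
\]
Taking $v=-\frac{x}{2(1+t)}$ in \eqref{eq:dual} gives
\[
\frac d{dt}\Fc_N(f_N^t)\le-\frac{\d+\frac12\E\mathcal V}{1+t}+\frac{\E\,m}{4(1+t)^2}.
\]
Combined with \eqref{eq:m}, this yields $\Psi_\sigma'\le\frac{a_N-\E\mathcal V}{4(1+t)}$. If $a_\infty=0$, the right-hand side is nonpositive. If $\s=0$, then $\E\mathcal V\to a_N$ boundedly as $\sigma\to0$, by Lemma~\ref{lem:coll}. In both cases, $\Psi_\sigma(t)\le\Psi_\sigma(P)+o(1)$ as $\sigma\to0$, for fixed $N$ and $t\ge P$.

By Lemma~\ref{lem:free}, \eqref{eq:tail}, and a change of variables,
\[
\Psi_\sigma(P)\le\Gc(\bmu^{\log(1+P)})+(a-a_\infty)\Ec(\mu^P)+CP^{-c}+\err\le\Gc(\mu_\infty)+CP^{-c}+\err .
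\]
Here we used Lemma~\ref{lem:relax} and, for $\s>0$, the bound $\Ec(\mu^P)\le CP^{-\s/2}$ that follows from \eqref{eq:smooth}.

Now let $\bar f$ be the rescaled law at time $t$ of the system without cutoff. We change variables in $\Psi_\sigma(t)$, discarding the term $aU\ge0$ if $\s>0$. Lower semicontinuity of $H_N(\cdot|\tilde\gamma^{\otimes N})$, with $\tilde\gamma\propto e^{-|\xi|^2/8}$, and Fatou's lemma give
\begin{align*}
\liminf_{\sigma\to0}\Psi_\sigma(t)&\ge\frac1N\int\Big(\log\bar f+\sum_i\frac{|\xi_i|^2}4+\frac{a_\infty}{2N}\sum_{i\ne j}\g(\xi_i-\xi_j)\Big)d\bar f\\
&=\Gc(\mu_\infty)+H_N(\bar f|\mu_\infty^{\otimes N})+a_\infty\E_{\bar f}[\mathsf F_N].
\end{align*}
Here $\mathsf F_N=\frac12\iint_{\xi\ne\xi'}\g(\xi-\xi')\,d(\frac1N\sum_i\delta_{\xi_i}-\mu_\infty)^{\otimes2}$ is the modulated energy. For $\s=0$ and a bounded background density, it satisfies $\mathsf F_N\ge-C\frac{\log N}N$ pointwise (see \cite[Lemma 3.4]{RS24} or \cite{HCRS25}). We conclude that
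\begin{equation}\label{eq:toeq}
H_N(\bar f|\mu_\infty^{\otimes N})\le CP^{-c}+\err .
\end{equation}

It remains to change the reference measure to $\bmu=\bmu^{\log(1+t)}$. Let $z=\mu_\infty/\bmu$. By \eqref{eq:mom} and \eqref{eq:eq}, there is $q\in(0,1)$, independent of $t$, with $\int z^{2q}d\mu_\infty\le C$. Since $z^q-1\le z^q(1-1/z)_+$, Cauchy--Schwarz gives
\[
\int z^q\,d\mu_\infty\le1+C\|\bmu-\mu_\infty\|_1^{1/2}\le1+CP^{-c},
\]
where the last step uses Pinsker's inequality, \eqref{eq:eq}, and Lemma~\ref{lem:relax}. Let $\bar f_1$ be the first marginal of $\bar f$. By the Donsker--Varadhan inequality and subadditivity,
\[
H_N(\bar f|\bmu^{\otimes N})=H_N(\bar f|\mu_\infty^{\otimes N})+\int\log z\,d\bar f_1\le\Big(1+\frac1q\Big)H_N(\bar f|\mu_\infty^{\otimes N})+\frac1q\log\int z^q\,d\mu_\infty .
\]
Together with \eqref{eq:toeq}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
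Apply Propositions~\ref{prop:finite} and~\ref{prop:large} with $P=N^{\alpha_1}$, where $\alpha_1>0$ is so small that $\err$ is bounded by a negative power of $N$. Then take $\alpha\le\alpha_1$ small enough.
\end{proof}

\section{The rate $1/N$}\label{sec:sharp}
Assume the hypotheses of Theorem~\ref{thm:sharp}. After rescaling space and time, $\beta=1$ and $\log(\mu^\circ/\gamma)$ is bounded with all its derivatives.

\subsection{The mean-field log density}

\begin{lemma}\label{lem:hess}
The function $h^\tau\coloneqq\bmu^\tau/\gamma$ satisfies $\sup_{\tau\ge0}\|\log h^\tau\|_{W^{2,\infty}}<\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:MFss},
\[
\p_\tau h=\Delta h-(\tfrac12\xi+u)\cdot\nabla h+Vh,\qquad u\coloneqq e^{-\s\tau/2}\k*\bmu,\qquad V\coloneqq\tfrac12\xi\cdot u .
\]
Since $z\cdot\k(z)=0$, we have $V=\frac12e^{-\s\tau/2}\sum_l\k^{l}*(\xi^l\bmu)$, where the index $l$ runs over the coordinates.

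By Lemma~\ref{lem:MF}, the fourth moment and all derivatives of $\bmu^\tau$ are bounded uniformly in $\tau\ge0$. Interpolating on unit balls between $L^1$ and a high $W^{j',\infty}$ norm gives $|\nabla^j\bmu^\tau|\le C_j(1+|\xi|)^{-2}$. So \eqref{eq:conv} yields
\[
\|u^\tau\|_{W^{2,\infty}}+\|V^\tau\|_{W^{2,\infty}}\le Ce^{-\s\tau/2},
\]
which is integrable in $\tau$ because $\s>0$.

The Feynman--Kac formula gives $h^\tau(\xi)=\E[h^0(Z_\tau)\exp\int_0^\tau V^{\tau-v}(Z_v)\,dv]$, where $Z_0=\xi$ and $dZ_v=-(\frac12Z_v+u^{\tau-v}(Z_v))\,dv+\sqrt2\,dW_v$. The first two derivatives of $Z_v$ in $\xi$ solve linear ordinary differential equations, and they are bounded by deterministic constants independent of $v$ and $\tau$. Hence $h$, $1/h$, $\nabla h$, and $\nabla^2h$ are uniformly bounded.
\end{proof}

\subsection{Relative entropy}
It was observed in \cite{FHM14} that the Fisher information controls $|x-y|^{-\s}$ for $\s<2$. The next lemma is a centered version of this fact, with an error of order $1/N$.

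\begin{lemma}\label{lem:comm}
Let $0<\s<2$ and $\mu=h\gamma$, with $\|\log h\|_\infty\le C$. Let $\varphi$ be symmetric, with $|\varphi(x,y)|\le|x-y|^{-\s}$ and $\varphi(x,x)=0$. There is $\omega=\omega(\d,\s)>0$ such that, for every $r\in(0,1]$ and every probability density $f_N$,
\[
\E_{f_N}\iint\varphi\,d(\mu_N-\mu)^{\otimes2}\le Cr^\omega I_N(f_N|\mu^{\otimes N})+Cr^{-\s}\Big(H_N(f_N|\mu^{\otimes N})+\frac1N\Big).
\]
\end{lemma}

\begin{proof}
Let $\tilde\varphi$ denote $\varphi$ centered in each variable with respect to $\mu$, so that the double integral equals $N^{-2}\sum_{i,j}\tilde\varphi(x_i,x_j)$. By linearity, we may treat separately the parts of $\varphi$ on $\{|x-y|>r\}$ and on $\{|x-y|\le r\}$.

For a bounded centered kernel, \cite[Theorem 4]{JW18} (see also \cite{LLN20}) states that
\[
\E_{\mu^{\otimes N}}\exp\Big(\frac{c}{N\|\tilde\varphi\|_\infty}\sum_{i,j}\tilde\varphi(x_i,x_j)\Big)\le C .
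\]
By the Donsker--Varadhan inequality, the first part therefore contributes at most $Cr^{-\s}(H_N+\frac1N)$.

Assume now that $\varphi$ is supported in $\{|x-y|\le r\}$. The diagonal terms contribute $O(1/N)$. Choose $q\in(\d/2,\d/\s)$ and let $\omega=\d/q-\s$. We have $\int|\nabla(\zeta\sqrt\gamma)|^2dx\le\int(|\nabla\zeta|^2+\frac\d4\zeta^2)\,d\gamma$. So the H\"older and Sobolev inequalities give
\[
\sup_y\int|\tilde\varphi(x,y)|\zeta(x)^2\,d\mu(x)\le Cr^\omega\int(|\nabla\zeta|^2+\zeta^2)\,d\mu .
\]
The centering terms are covered by first taking $\zeta=1$ for the kernel $\varphi$.

Let $\mathcal H$ be the Hilbert space of functions with $\mu$-mean zero, normed by $\|\nabla\zeta\|_{L^2(\mu)}$. By the Poincar\'e inequality for $\mu$, the right-hand side above is at most $Cr^\omega\|\zeta\|_{\mathcal H}^2$ on $\mathcal H$. By Cauchy--Schwarz, the functionals $l_y(\zeta)\coloneqq\int\tilde\varphi(\cdot,y)\zeta\,d\mu$ then satisfy $\|l_y\|_{\mathcal H^*}\le Cr^\omega$. Also, $\int l_y\,d\mu(y)=0$.

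Fix $i$, and set $\Phi\coloneqq(f_N/\mu^{\otimes N})^{1/2}$ and $\mathsf l_i\coloneqq\frac1N\sum_{j\ne i}l_{x_j}$. Freeze the variables $x_j$ with $j\ne i$, and write $\Phi=\Phi_0+\zeta$, where $\Phi_0=\int\Phi\,d\mu(x_i)$ and $\zeta\in\mathcal H$. Since $\tilde\varphi$ is centered, the term with $\Phi_0^2$ vanishes, and
\[
\int\frac1N\sum_{j\ne i}\tilde\varphi(x_i,x_j)\Phi^2\,d\mu(x_i)\le Cr^\omega\|\zeta\|_{\mathcal H}^2+2\Phi_0\mathsf l_i(\zeta)\le Cr^\omega\|\zeta\|_{\mathcal H}^2+r^{-\omega}\Phi_0^2\|\mathsf l_i\|_{\mathcal H^*}^2 .
\]
We use $\Phi_0^2\le\int\Phi^2d\mu(x_i)$, integrate in the other variables, and average over $i$. The off-diagonal sum is thus at most $Cr^\omega I_N+r^{-\omega}\max_i\E_{f_N}\|\mathsf l_i\|^2_{\mathcal H^*}$.

A sum of at most $N$ independent centered Hilbert space vectors, each of norm at most $b$, has norm exceeding $z$ with probability at most $2e^{-z^2/(2Nb^2)}$ \cite{Pin94}. Hence $\E_{\mu^{\otimes N}}\exp(cNr^{-2\omega}\|\mathsf l_i\|^2_{\mathcal H^*})\le C$. The Donsker--Varadhan inequality gives $\E_{f_N}\|\mathsf l_i\|^2_{\mathcal H^*}\le Cr^{2\omega}(H_N+\frac1N)$, which completes the proof.
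\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Consider the system driven by $\k_\sigma$. In self-similar coordinates its force is $\k^\tau\coloneqq e^{-\s\tau/2}\k_{\sigma e^{-\tau/2}}$, which is smooth, odd, divergence-free, and orthogonal to its argument. Let $H_N$ and $I_N$ be the entropy and Fisher information of $\bar f_N^\tau$ relative to $(\bmu^\tau)^{\otimes N}$, and let $\bmu_N$ be the rescaled empirical measure. The standard entropy computation \cite[Lemma 3.2]{RS24} gives
\[
\frac{dH_N}{d\tau}\le-I_N+C\sigma^{\d-\s}\sqrt{I_N}-\frac12\E\iint\big(\nabla\log h^\tau(\xi)-\nabla\log h^\tau(\xi')\big)\cdot\k^\tau(\xi-\xi')\,d(\bmu_N-\bmu^\tau)^{\otimes2}.
\]
The second term accounts for $\|(\k^\tau-e^{-\s\tau/2}\k)*\bmu^\tau\|_\infty\le C\sigma^{\d-\s}$. The contribution of $\nabla\log\gamma$ to the last term vanishes by orthogonality.

By Lemma~\ref{lem:hess}, the kernel in the last term is bounded by $Ce^{-\s\tau/2}|\xi-\xi'|^{-\s}$. Apply Lemma~\ref{lem:comm} with a fixed $r$, so small that its Fisher information term is at most $\frac14I_N$. As in \cite{RS24}, the Gaussian LSI, the Holley--Stroock perturbation lemma, and tensorization give $I_N\ge cH_N$. Therefore
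\[
\frac{dH_N}{d\tau}\le-cH_N+Ce^{-\s\tau/2}\Big(H_N+\frac1N\Big)+C\sigma^{2(\d-\s)} .
\]
We integrate this inequality and let $\sigma\to0$. For any $\kappa<\min(c,\s/2)$, we obtain $H_N(\tau)\le Ce^{-\kappa\tau}(H_N(0)+\frac1N)$. In the original coordinates, this is \eqref{eq:sharp}.
\end{proof}

\end{document}
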